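\documentclass[10pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sE}{\mathsf{E}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\LIM}{LIM}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\title{Restoration of Isotropy on the Sierpi\'nski Carpet}
\author{Claude}
\date{Autonomous unpublished manuscript}

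\begin{document}
\maketitle

\begin{abstract}
The \emph{pre-Sierpi\'nski carpet} $P_n$ is the union of the $8^n$ squares kept at stage $n$ of the construction of the carpet. Suppose it is made of a material whose horizontal and vertical conductivities differ. Barlow, Hattori, Hattori and Watanabe (1997) showed that the ratio of its two effective resistances eventually lies between universal constants, and conjectured that this ratio tends to $1$. We prove the conjecture, together with its analogue for $p$-energies for every $p$ above the conformal dimension of the carpet, in particular for every $p\ge2$. For these $p$ we also show that the self-similar $p$-energy on the carpet is unique up to a constant, and that the rescaled energies converge to it along the full sequence.
\end{abstract}

\tableofcontents

\section{Introduction}

The \emph{Sierpi\'nski carpet} is the fractal obtained from $Q=[0,1]^2$ by repeatedly deleting middle ninths. Let $F_1,\dots,F_8$ be the maps $x\mapsto(x+z)/3$ with $z\in\{0,1,2\}^2\setminus\{(1,1)\}$. For a word $w=w_1\cdots w_n$, put $|w|=n$, $F_w=F_{w_1}\circ\cdots\circ F_{w_n}$ and $Q_w=F_w(Q)$. The \emph{pre-carpet} is $P_n=\bigcup_{|w|=n}Q_w$, and the carpet is $K=\bigcap_nP_n$.

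Fix $p\in(1,\infty)$. Let $\cS$ be the four-element group generated by the reflections in the lines $x_1=1/2$ and $x_2=1/2$. A \emph{material} is a Borel function $W\colon Q\times\RR^2\to[0,\infty)$ which is convex in the second variable and satisfies, for some $\Lambda\geq1$ and all $t\in\RR$, $\sigma\in\cS$,
\[
W(x,t\xi)=|t|^pW(x,\xi),\qquad \Lambda^{-1}|\xi|^p\le W(x,\xi)\le\Lambda|\xi|^p,\qquad W(\sigma x,(D\sigma)\xi)=W(x,\xi).
\]
Filling each square of $P_n$ with this material gives the energy
\[
\sE_n(g):=\sum_{|w|=n}\int_QW\big(x,\nabla(g\circ F_w)(x)\big)\,dx,\qquad g\in W^{1,p}(P_n).
\]
The \emph{horizontal conductance} $\cC_n^{\mathrm h}$ is the minimum of $\sE_n(g)$ over all $g$ equal to $0$ on the left side of $Q$ and to $1$ on the right side. The \emph{vertical conductance} $\cC_n^{\mathrm v}$ is defined with the bottom and top sides. The basic example is
\begin{equation}\label{eq:example}
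p=2,\qquad W(x,\xi)=\xi_1^2+r^{-1}\xi_2^2\qquad(r>0),
\end{equation}
for which the two conductances are the reciprocals of the effective resistances of an anisotropic sheet.

There is a number $\rho=\rho(p)$ such that both conductances are within constant factors of $\rho^{-n}$ \cite{BB90,BK}. Its value is unknown. One has $\rho>1$ exactly when $p>p_c$, where $p_c\le\log8/\log3<2$ is the Ahlfors regular conformal dimension of $K$ (see \cite{Kig,Shi}). This is the range we consider.

Let us recall what is known about limits. For the isotropic material with $p=2$, Barlow and Bass \cite{BB89} constructed Brownian motion on $K$ as a subsequential limit, and Kusuoka and Zhou \cite{KZ} gave a second construction using graphs. Barlow, Bass, Kumagai and Teplyaev \cite{BBKT} proved that the limit is unique up to a constant time change. Building on this, Cao and Chen \cite{CC} showed that $\rho^n\cC_n^{\mathrm h}$ converges. For $p\ne2$, self-similar $p$-energies were constructed by Shimizu \cite{Shi} and Kigami \cite{Kig} for $p>p_c$, and by Murugan and Shimizu \cite{MS} for all $p>1$. These constructions pass to subsequences, and uniqueness was left open; see \cite{MS,KS}.

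The argument of \cite{BBKT} uses all eight symmetries of the square. It also uses the fact that a difference of quadratic forms is a quadratic form. So it covers neither \eqref{eq:example} with $r\neq1$ nor $p\ne2$. For \eqref{eq:example}, Barlow, Hattori, Hattori and Watanabe \cite{BHHW95,BHHW97} proved that all limit points of $\cC_n^{\mathrm h}/\cC_n^{\mathrm v}$ lie between two positive constants independent of $r$. They called this \emph{weak homogenization}, and conjectured \emph{strong homogenization}: the ratio tends to $1$ for every $r$. To our knowledge this has remained open. Our main result proves it.

\begin{thm}\label{thm:main}
Let $p>p_c$ and let $W$ be a material. Then $\rho^n\cC_n^{\mathrm h}$ and $\rho^n\cC_n^{\mathrm v}$ converge as $n\to\infty$ to the same limit in $(0,\infty)$. In particular, $\cC_n^{\mathrm h}/\cC_n^{\mathrm v}\to1$.
\end{thm}

Behind Theorem \ref{thm:main} is a uniqueness statement for $p$-energies which does not assume symmetry in the diagonals (Theorem \ref{thm:unique} below).

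\begin{rmk}
We do not treat $1<p\le p_c$ or materials without the symmetry $\cS$, and we obtain no rate of convergence.
\end{rmk}

\subsection{Axioms of $p$-Energies}\label{sec:axioms}

Let $V_n\subset K$ be the set of corners of the squares $Q_w$ with $|w|=n$. For $f\colon V_n\to\RR$, put
\[D_n(f):=\sum_{|w|=n}\ \sum_{e\text{ a side of }Q_w}|\Delta_ef|^p,
\]
where $\Delta_ef$ is the increment of $f$ between the endpoints of $e$. The Sobolev space of the carpet is
\[
\cF:=\Big\{f\in C(K):\sup_n\rho^nD_n(f)<\infty\Big\}.
\]
We call $\cE'\colon\cF\to[0,\infty)$ a \emph{$p$-energy} if it has the following properties.
\begin{enumerate}[label=\Roman*]
\item\label{ax:norm} \textbf{Seminorm.} $(\cE')^{1/p}$ is a seminorm.
\item\label{ax:bound} \textbf{Boundedness.} There is $C$ such that $\cE'(f)\le C\sup_n\rho^nD_n(f)$ for all $f$.
\item\label{ax:self} \textbf{Self-similarity.} $\cE'(f)=\rho\sum_{i=1}^8\cE'(f\circ F_i)$.
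\item\label{ax:sym} \textbf{Reflection symmetry.} $\cE'(f\circ\sigma)=\cE'(f)$ for $\sigma\in\cS$.
\end{enumerate}
The energies of \cite{Shi,Kig,MS} satisfy these axioms. Those papers use cell averages in place of corner values, which for $p>p_c$ gives the same space with an equivalent norm. We assume no Markov property, no strict convexity and no lower bound.

\subsection{Outline of Main Results}

From now on $p>p_c$. In Section \ref{sec:ref} we fix one nonzero $p$-energy $\cE$, which is invariant under all the symmetries of $Q$.

\begin{thm}\label{thm:unique}
Every $p$-energy equals $\kappa\cE$ for some constant $\kappa\ge0$.
\end{thm}

To compare functions on $P_n$ with functions on $K$, put $d_n(g,f):=\max_{|w|=n}|\int_Qg\circ F_w\,dx-f(F_w0)|$, and write $g_n\to f$ if $d_n(g_n,f)\to0$. We say that $\rho^n\sE_n$ \emph{$\Gamma$-converges} to $\cE'\colon C(K)\to[0,\infty]$ if $\liminf\rho^n\sE_n(g_n)\ge\cE'(f)$ whenever $g_n\to f$, and if each $f$ has a \emph{recovery sequence} $g_n\to f$ with $\rho^n\sE_n(g_n)\to\cE'(f)$. Energies are taken to be $\infty$ off $\cF$.

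\begin{thm}\label{thm:gamma}
For each material $W$ there is $\kappa\in(0,\infty)$ such that $\rho^n\sE_n$ $\Gamma$-converges to $\kappa\cE$.
\end{thm}

The form of two of our steps, an iteration and a comparison between scales, follows Devlin's proof that Liouville first passage percolation converges almost surely \cite{Dev}, which in turn develops an argument of Gwynne and Miller \cite{GM}. Suppose two metrics compare with Lipschitz constant $C_0$, and a proportion $\frac1{A+1}$ of every geodesic lies in good regions, where they compare with a better constant $t$. Then they compare with constant $\frac A{A+1}C_0+\frac1{A+1}t$. If $A$ does not depend on $C_0$, repeating this step drives the constant down to $t$. A separate comparison between scales then controls the normalizing constants. Armstrong, Bou-Rabee and Kuusi \cite{ABK} have used related ideas for quadratic energies in a random environment.

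We run this iteration with energy measures in place of geodesics. In \cite{Dev}, good regions come from the independence of the field across annuli. The carpet has no randomness, so we need another source, and this is the main work of the paper. It has two parts.

First, near a typical point any two functions of finite energy are proportional to first order. So the local ratio of two energies does not depend on the function being measured, and the good region can be defined as the set where this ratio is at most $t$. For $p=2$ this one-dimensionality is a theorem of Hino \cite{Hino}. Our proof uses normal currents, following the approach of Eriksson-Bique and Murugan \cite{EM}.

Second, if the good set carries any energy, then it carries a fixed proportion of the energy of every function. It cannot conduct in only one direction, since current confined to straight rows has the wrong scaling exponent; this is the mechanism behind \cite{BHHW97}. Once it conducts in both directions, a reflection argument in the style of Bourdon and Kleiner \cite{BK} gives the lower bound.

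These steps identify every subsequential limit of $\rho^n\sE_n$ up to a constant. In Section \ref{sec:proof} we show that a constant achieved at one large scale is almost achieved at all larger scales, so the constant does not depend on the subsequence.

\section{Preliminaries}

\subsection{Notation}

We write $p'=p/(p-1)$ and $K_w=F_w(K)$, and call $|w|$ the \emph{level} of $K_w$ and $Q_w$. Let $\Sigma=\{1,\dots,8\}^{\mathbb N}$, and let $[w]\subset\Sigma$ be the cylinder of sequences starting with $w$. Functions on $K$ are also viewed as functions on $\Sigma$, through the address map $\Sigma\to K$. Unless indicated otherwise, constants $C,c>0$ depend only on $p$ and the fixed objects of Section 2, and in Section \ref{sec:proof} also on $W$.

\subsection{A Reference Energy}\label{sec:ref}

Our starting point is the following up-to-constants estimate \cite{BB90,BK,Kig,Shi}. The references use the graph whose vertices are the squares. Local averaging passes between that graph and $V_n$ and changes energies by bounded factors.

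\begin{prop}\label{prop:constants}
Let $p>p_c$. Then $\rho>1$, and there is $C$ such that the following holds for all $n$. Some function on $V_n$ equal to $0$ on the left side and $1$ on the right side has $D_n\le C\rho^{-n}$. Moreover,
\begin{equation}\label{eq:morrey}
(\osc_{V_n}f)^p\le C\rho^nD_n(f)\qquad\text{for all }f\colon V_n\to\RR.
\end{equation}
\end{prop}

Put $O_k(f):=\rho^k\sum_{|w|=k}(\osc_{K_w}f)^p$. Applying \eqref{eq:morrey} in each cell of level $k$ gives, for $f\in C(K)$,
\begin{equation}\label{eq:osc}
\tfrac14\rho^kD_k(f)\le O_k(f)\le C\liminf_{n\to\infty}\rho^nD_n(f).
\end{equation}
Fix a Banach limit $\LIM$, that is, a positive shift-invariant linear extension of the limit to bounded sequences. For $f,g\in\cF$, define
\[
\cE(f;g):=\LIM_n\ \rho^n\sum_{|w|=n}\ \sum_{e\text{ a side of }Q_w}|\Delta_ef|^{p-2}\Delta_ef\,\Delta_eg,\qquad\cE(f):=\cE(f;f).
\]
By shift invariance, $\cE(f;g)=\rho\sum_i\cE(f\circ F_i;g\circ F_i)$. By H\"older's inequality, there is therefore a finite signed measure $\mu_{f;g}$ on $\Sigma$ with
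\[
\mu_{f;g}([w])=\rho^{|w|}\cE(f\circ F_w;g\circ F_w).
\]
The \emph{energy measure} of $f$ is $\mu_f:=\mu_{f;f}$.

\begin{lemma}\label{lem:basic}\leavevmode
\begin{enumerate}
\item\label{b:energy} $\cE$ is a $p$-energy, invariant under all symmetries of $Q$. It is comparable to $\sup_kO_k$ and to $\liminf_kO_k$.
\item\label{b:lsc} With the norm $\cE^{1/p}$, the space $\cF/\RR$ is a uniformly convex Banach space whose bounded sets are equicontinuous. If $f_j\to f$ uniformly and $\sup_j\cE(f_j)<\infty$, then $f\in\cF$ and $f_j\to f$ weakly. In particular, every continuous seminorm is lower semicontinuous along such sequences.
\item\label{b:calc} We have $|\mu_{f;g}|(B)\le\mu_f(B)^{1/p'}\mu_g(B)^{1/p}$ for Borel $B$, and $f\mapsto\mu_{f;g}$ is continuous in total variation. Also $\frac d{dt}\cE(f+tg)|_{t=0}=p\,\cE(f;g)$. For $\psi\in C^1(\RR^2)$ and $G=(g_1,g_2)\in\cF^2$,
\[
\mu_{f;\psi(G)}=\partial_1\psi(G)\,\mu_{f;g_1}+\partial_2\psi(G)\,\mu_{f;g_2}.
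\]
\item\label{b:dom} If $f_1,\dots,f_N\in\cF$ and $g\colon K\to\RR$ satisfy $\osc_{K_w}g\le\sum_i\osc_{K_w}f_i$ for every $w$, then $g\in\cF$ and $\mu_g\le C_N\sum_i\mu_{f_i}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Item \ref{b:energy} follows from \eqref{eq:osc}. It gives $\osc_{K_w}f\le C\rho^{-|w|/p}\cE(f)^{1/p}$, hence equicontinuity. Completeness follows because $\sup_n\rho^nD_n$ is lower semicontinuous under uniform convergence. By homogeneity and compactness, for each $\eta>0$ there is $C_\eta$ such that
\begin{equation}\label{eq:convex}
|s-t|^p\le\eta(|s|^p+|t|^p)+C_\eta\, b(s,t)\qquad(s,t\in\RR),
\end{equation}
where $b(s,t)$ may be either $\frac{|s|^p+|t|^p}2-|\frac{s+t}2|^p$ or $|t|^p-|s|^p-p|s|^{p-2}s(t-s)$. The first choice gives uniform convexity, hence reflexivity. The functionals $f\mapsto f(x)-f(y)$ are continuous, so they identify weak limits. This proves item \ref{b:lsc}.

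For $\varphi\in C(K)$, the integral $\int\varphi\,d\mu_{f;g}$ is the Banach limit defining $\cE(f;g)$, with each term weighted by the value of $\varphi$ at an endpoint of $e$. So item \ref{b:calc} follows from H\"older's inequality and Taylor's formula applied to the sums. For item \ref{b:dom}, apply item \ref{b:energy} in each cell to get the inequality on cylinders.
\end{proof}

\subsection{Interpolation}

A \emph{horizontal potential} is a function in $\cF$ with values in $[0,1]$ which equals $0$ on the left side and $1$ on the right side. \emph{Vertical potentials} are defined likewise. By \eqref{eq:morrey} applied in each cell, the functions in Proposition \ref{prop:constants} have a subsequential limit in $\cF$. Truncating it gives a horizontal potential.

Call a horizontal potential \emph{balanced} if it is invariant under the top-bottom reflection, and a vertical one balanced if it is invariant under the left-right reflection. Averaging a potential with its mirror image makes it balanced.

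Let $\sx$ and $\sy$ be balanced horizontal and vertical potentials. For $g\colon V_k\to\RR$ and $|w|=k$, let $b_w$ be the bilinear function on $Q$ which agrees with $g\circ F_w$ at the four corners. Define $J_kg$ by
\[
(J_kg)\circ F_w:=b_w(\sx,\sy).
\]
Since the potentials are balanced, these definitions agree on common sides. The function $J_kg$ extends $g$, and on each cell it lies between the extreme corner values. Let $X_w(g)$ and $Y_w(g)$ be the sums of $|\Delta_eg|^p$ over the horizontal and the vertical sides of $Q_w$, respectively. Lemma \ref{lem:basic}(\ref{b:dom}) gives
\begin{equation}\label{eq:interp}
\mu_{(J_kg)\circ F_w}\le C\big(X_w(g)\,\mu_{\sx}+Y_w(g)\,\mu_{\sy}\big).
\end{equation}
We fix one pair $(\sx,\sy)$ and use it everywhere except in Lemma \ref{lem:cross}. Then $\cE(J_kg)\le C\rho^kD_k(g)$. It follows that $\cF$ is dense in $C(K)$. Also $J_kf\to f$ weakly for $f\in\cF$, so $\cF$ is separable.

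For $f\in\cF$, let $H_if$ minimize $\cE$ among functions agreeing with $f$ on $V_i$. We call such a function a \emph{spline}. We have $\cE(H_if)\le\cE(f)$, and so $H_if\to f$ uniformly by equicontinuity. By uniform convexity the convergence holds in norm, so splines are dense. A spline $u=H_if$ satisfies
\begin{equation}\label{eq:spline}
\cE(u;g)=0\ \text{ if }g|_{V_i}=0,\qquad\text{and hence}\qquad|\cE(u;g)|=|\cE(u;J_ig)|\le C_u\|g\|_\infty\ \text{ for all }g\in\cF.
\end{equation}

\subsection{Energy Along Straight Lines}

The pre-carpet $P_n$ has $2^n$ unbroken rows. The strict inequality in the next lemma says that these rows alone conduct exponentially worse than the whole pre-carpet.

\begin{lemma}\label{lem:rho}
We have $3^p/8\le\rho<3^{p-1}/2$.
\end{lemma}

\begin{proof}
For the first inequality, apply \eqref{eq:morrey} to $f(x)=x_1$ and let $n\to\infty$.

For the second, fix a small $\eta>0$. Let $\pi$ be the law on $[0,1]$ whose ternary digits are independent and equal to $0,1,2$ with probabilities $\frac12-\eta,2\eta,\frac12-\eta$. Let $\mathsf L,\mathsf R,\mathsf T,\mathsf B$ be the functionals which average over the left, right, top and bottom sides with respect to $\pi$. Put $\ell=\mathsf L-\mathsf R$ and let $a$ be its norm in the dual of $\cF/\RR$. Differences of these four functionals have norm at most $C$, and $a\ge\cE(\sx)^{-1/p}$. Both bounds are uniform in $\eta$.

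We can write $\ell(f)=\sum_i\ell_i(f\circ F_i)$ as follows. For the top-middle, left-middle and top-left squares, take respectively
\[
\ell_i=\tfrac12\ell,\qquad\ell_i=\eta(2\mathsf L-\mathsf T-\mathsf B),\qquad\ell_i=\tfrac{1-\eta}2\,\ell+\eta\,\ell',\quad\text{where }\ell'=\mathsf B-\tfrac12(\mathsf L+\mathsf R).
\]
The other five are obtained by reflection, with a change of sign under the left-right reflection. The contributions of interior sides cancel.

The left-right reflection sends $\ell$ to $-\ell$ and fixes $\ell'$. So the two functionals $\frac{1-\eta}2\ell\pm\eta\ell'$ have the same norm. The dual of a uniformly convex space is uniformly smooth, so this norm is at most $\frac{1-\eta}2a+o(\eta)$. By H\"older's inequality and self-similarity,
\[
\rho^{p'/p}a^{p'}\le\sum_i\|\ell_i\|^{p'}\le2\Big(\frac a2\Big)^{p'}+4\Big(\frac{1-\eta}2a+o(\eta)\Big)^{p'}+C\eta^{p'}.
\]
For small $\eta$ the right side is less than $6(a/2)^{p'}$. Hence $\rho<6^{p-1}2^{-p}$.
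\end{proof}

Next we show that little energy lies near the boundaries of cells, uniformly in their level. For $p=2$, estimates of this kind go back to Hino \cite{Hino}. Let $S_{k,l}\subset\Sigma$ be the union of the cylinders $[ww']$ such that $|w|=k$, $|w'|=l$ and $Q_{w'}$ meets $\partial Q$. These sets decrease in $l$.

\begin{lemma}\label{lem:collar}
For each $f\in\cF$, we have $\lim_{l\to\infty}\sup_{k\ge0}\mu_f(S_{k,l})=0$.
\end{lemma}

\begin{proof}
We use a hole-filling argument. By density it is enough to treat a spline $u=H_if$. For $k<i\le l$ we have $S_{k,l}\subset S_{i,l-i+k}$, so we may assume $k\ge i$. Put $e_l=\mu_u(S_{k,l})$ and $j=k+l$, and let $m\ge1$ be chosen below.

Extend $u|_{V_j}$ to $V_{j+m}$ by Euclidean bilinear interpolation in each square of level $j$, and let $I$ be the image of this extension under $J_{j+m}$. Let $|w|=j$. By \eqref{eq:interp}, each cylinder of level $j+m$ inside $[w]$ has $\mu_I$-mass at most
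\[
C\rho^{j+m}3^{-mp}(\osc_{K_w}u)^p\le C\rho^m3^{-mp}\mu_u([w]).
\]
At most $4\cdot3^m$ of these cylinders belong to $S_{k,l+m}$. Since $\rho3^{1-p}<1$, we can fix $m$, independently of $k$ and $l$, so that
\[
\mu_I(S_{k,l+m})\le2^{-p}e_l,\qquad\mu_I(S_{k,l})\le Ce_l.
\]

Let $\zeta$ be the image under $J_{j+1}$ of the indicator of the corners of the level-$(j+1)$ squares making up $S_{k,l+1}$. Then $\zeta=1$ on $S_{k,l+1}$ and $\zeta=0$ off $S_{k,l}$. Also $\mu_\zeta([w])\le C\rho^j$ for $|w|=j$. Put $g=u+\zeta(I-u)$. On $K_w$ we have $|I-u|\le\osc_{K_w}u$. So Lemma \ref{lem:basic}(\ref{b:dom}), applied in each cell of level $j$, gives $\mu_g(S_{k,l})\le Ce_l$.

The function $g-u$ vanishes on $V_j\supset V_i$ and off $S_{k,l}$, and $g=I$ on $S_{k,l+m}$. By \eqref{eq:spline} and H\"older's inequality,
\[
e_l=\mu_{u;g}(S_{k,l})\le\tfrac12e_l+C(e_l-e_{l+m})^{1/p'}e_l^{1/p}.
\]
Thus $e_{l+m}\le(1-c)e_l$, with $c$ independent of $k$ and $l$.
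\end{proof}

Every address of a point with more than one address lies in $\bigcup_k\bigcap_lS_{k,l}$. So energy measures do not charge such addresses, and we may also regard them as measures on $K$.

\section{Setup for Theorem \ref{thm:main}}

A subsequential limit of $\rho^n\sE_n$ is not known in advance to be self-similar, because passing to a cell shifts the subsequence. We therefore work with the following objects.

\begin{defn}\label{def:tower}
A \emph{tower} is a sequence $(\cE_k)_{k\ge0}$ of functionals on $\cF$ satisfying Axioms \ref{ax:norm} and \ref{ax:sym}, such that $\cE_k\le C\cE$ for some $C$ independent of $k$, and
\[
\cE_k(f)=\rho\sum_{i=1}^8\cE_{k+1}(f\circ F_i).
\]
Its energy measures are defined by $\mu^k_f([w])=\rho^{|w|}\cE_{k+|w|}(f\circ F_w)$.
\end{defn}

This section is devoted to the following one-step improvement.

\begin{prop}\label{prop:iterate}
Let $(\cE_k)$ be a tower. Let $\kappa$ be the infimum of $\cE_0(f)/\cE(f)$ over nonconstant $f\in\cF$, and let $t>\kappa$. There is $A>0$ with the following property. If $C_0\ge t$ and $\cE_k\le C_0\cE$ for all $k$, then $\cE_k\le C_1\cE$ for all $k$, where
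\[
C_1:=\frac A{A+1}\,C_0+\frac1{A+1}\,t.
\]
\end{prop}

The constant $A$ may depend on the tower and on $t$. What matters is that it does not depend on $C_0$, so that the proposition can be applied to its own conclusion.

\subsection{Defining the Good Set}

We need the following theorem of De Philippis and Rindler \cite[Corollary 1.12]{DPR}, in the planar case. A \emph{normal current} is a finite $\RR^2$-valued measure on $\RR^2$ whose distributional divergence is a finite measure.

\begin{thm}\label{thm:DPR}
Let $T_1,T_2$ be normal currents and let $\lambda$ be a finite measure on $\RR^2$ with $\lambda\ll|T_1|$ and $\lambda\ll|T_2|$. If the vectors $dT_1/d|T_1|$ and $dT_2/d|T_2|$ are linearly independent $\lambda$-a.e., then $\lambda$ is absolutely continuous with respect to Lebesgue measure.
\end{thm}

Let $(f_j)$ be dense in $\cF$ and put $\nu=\sum_j2^{-j}(1+\cE(f_j))^{-1}\mu_{f_j}$. Every energy measure is absolutely continuous with respect to $\nu$. Write $|f|_x:=(d\mu_f/d\nu)(x)^{1/p}$.

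Densities with respect to $\nu$ are a.e.\ limits of ratios over cylinders. So inequalities valid in each cell pass to densities. In particular, given $f,g\in\cF$, for $\nu$-a.e.\ $x$ the function $|\cdot|_x$ is a seminorm on the rational span of $f$ and $g$. We extend it to the real span by continuity.

\begin{lemma}\label{lem:dimone}
Let $f,g\in\cF$. For $\nu$-a.e.\ $x$ with $|f|_x>0$, there is $\alpha\in\RR$ such that $|g-\alpha f|_x=0$.
\end{lemma}

\begin{proof}
Put $\Phi=(f,g)$. We first show that $\Phi(K)$ has zero area. For each $k$ its area is at most $\sum_{|w|=k}\osc_{K_w}f\cdot\osc_{K_w}g$. If $p\le2$, this is $O(\rho^{-2k/p})$ by Lemma \ref{lem:basic}(\ref{b:energy}). If $p>2$, H\"older's inequality and Lemma \ref{lem:rho} bound it by $O(8^{k(1-2/p)}\rho^{-2k/p})=O((8/9)^k)$. Both bounds tend to $0$.

For $u\in\cF$, define the $\RR^2$-valued measure $M_u=(\mu_{u;f},\mu_{u;g})$. If $u$ is a spline and $\varphi\in\cF$, then $T=\Phi_*(\varphi M_u)$ is a normal current. Indeed, for $\psi\in C_c^1(\RR^2)$, the chain rule gives
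\[
\int\nabla\psi\cdot dT=\int\varphi\,d\mu_{u;\psi(\Phi)}=\cE\big(u;\varphi\,\psi(\Phi)\big)-\int\psi(\Phi)\,d\mu_{u;\varphi},
\]
and by \eqref{eq:spline} this is bounded by a constant times $\|\psi\|_\infty$.

Splines are dense in $\cF$. Also $\cF$ is dense in $C(K)$, and $\nu$ may be regarded as a measure on $K$. So by Lemma \ref{lem:basic}(\ref{b:calc}), the measure $\Phi_*(\varphi M_u)$ is a total variation limit of normal currents for \emph{every} $u\in\cF$ and every bounded Borel function $\varphi$.

Write $M_f=\mathbf a\,\nu$ and $M_g=\mathbf b\,\nu$. We claim that $\det(\mathbf a,\mathbf b)=0$ $\nu$-a.e. Otherwise there is a set $B$ with $\nu(B)>0$ on which the matrix $(\mathbf a,\mathbf b)$ has bounded inverse. For the coordinate vectors $\mathbf e_1,\mathbf e_2$, we can then write $1_B\mathbf e_i=\varphi_{i1}\mathbf a+\varphi_{i2}\mathbf b$ with bounded Borel coefficients. Put $\lambda=\Phi_*(1_B\nu)$. By the previous paragraph, there are normal currents $T_i$ within total variation distance $\nu(B)/10$ of $\mathbf e_i\lambda$.

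By Markov's inequality, there is a set of positive $\lambda$-measure on which $dT_i/d\lambda$ is within $1/4$ of $\mathbf e_i$ for both $i$. By Theorem \ref{thm:DPR}, the restriction of $\lambda$ to this set is absolutely continuous. This is impossible, since $\lambda$ is carried by $\Phi(K)$. The claim follows.

Let $\beta$ and $\beta'$ be the densities of $\mu_{f;g}$ and $\mu_{g;f}$. The claim says that $\beta\beta'=|f|_x^p|g|_x^p$. H\"older's inequality gives $|\beta|\le|f|_x^{p-1}|g|_x$ and $|\beta'|\le|g|_x^{p-1}|f|_x$. Hence $|\beta|=|f|_x^{p-1}|g|_x$. Now use \eqref{eq:convex} with the second choice of $b$. For a.e.\ $x$ it gives
\[
|g-\alpha f|_x^p\le\eta\big(|\alpha|^p|f|_x^p+|g|_x^p\big)+C_\eta\Big(|g|_x^p-|\alpha|^p|f|_x^p-p|\alpha|^{p-2}\alpha\big(\beta-\alpha|f|_x^p\big)\Big),
\]
first for rational $\alpha$ and $\eta$, and then for all real $\alpha$ by continuity. For $\alpha=\beta/|f|_x^p$, the expression multiplying $C_\eta$ is zero. Let $\eta\to0$.
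\end{proof}

\begin{lemma}\label{lem:ratio}
Let $(\cE_k)$ be a tower. There are Borel functions $\phi_k\ge0$ on $\Sigma$ such that $\mu_f^k=\phi_k\,\mu_f$ for all $f\in\cF$. For each $t$, the functionals
\begin{equation}\label{eq:good}
\cG_k(f):=\mu_f(\{\phi_k\le t\})
\end{equation}
form a tower.
\end{lemma}

\begin{proof}
We have $\mu_f^k\le C\mu_f$. Put $|f|_{k,x}=(d\mu_f^k/d\nu)(x)^{1/p}$. On the span of any two given functions, this is a.e.\ a seminorm bounded by $C|\cdot|_x$.

For $\nu$-a.e.\ $x$, there is a first $j$ with $|f_j|_x>0$. Put $\phi_k(x)=|f_j|_{k,x}^p/|f_j|_x^p$. Given $g\in\cF$, Lemma \ref{lem:dimone} provides, for a.e.\ $x$, a number $\alpha$ such that both seminorms vanish on $g-\alpha f_j$. Hence $|g|_{k,x}^p=\phi_k(x)|g|_x^p$.

For Borel $B\subset\Sigma$ and a letter $i$, we have $\mu_f^k(iB)=\rho\,\mu^{k+1}_{f\circ F_i}(B)$ and $\mu_f(iB)=\rho\,\mu_{f\circ F_i}(B)$. So $\phi_k(ix)=\phi_{k+1}(x)$ for $\mu_{f\circ F_i}$-a.e.\ $x$, which gives the recursion for $\cG_k$. Each $\sigma\in\cS$ acts on $\Sigma$ letter by letter, and it carries $\mu_f^k$ to $\mu_{f\circ\sigma}^k$ and $\mu_f$ to $\mu_{f\circ\sigma}$. So $\phi_k\circ\sigma=\phi_k$ a.e., which gives Axiom \ref{ax:sym}. Axiom \ref{ax:norm} follows by integrating the triangle inequality for $|\cdot|_x$. Finally, $\cG_k\le\cE$.
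\end{proof}

\subsection{The Proportion of Energy in the Good Set}

In this subsection, $(\cG_k)$ is a tower of the form \eqref{eq:good} such that $\cG_0$ is not identically zero. For $\tau>0$, put $\cH_k:=\cG_k+\tau\cE$. This is again a tower. We first show that the good set conducts in both directions.

\begin{lemma}\label{lem:cross}
There is $c_0>0$ such that for each $\tau>0$ and all sufficiently large $k$, every horizontal or vertical potential $h$ satisfies $\cH_k(h)\ge c_0$.
\end{lemma}

\begin{proof}
Suppose not, and fix $\eta>0$. Then there are $\tau>0$ and potentials $h_k$, for infinitely many $k$, such that $\cG_k(h_k)\le\eta$ and $\cE(h_k)\le\eta/\tau$. We may assume they are all vertical, since the argument below is the same with the coordinates exchanged. By Axioms \ref{ax:norm} and \ref{ax:sym}, we may assume they are balanced.

Fix $m\ge1$. We construct $\chi\colon V_m\to[0,1]$ with small horizontal increments. A row of level $m$ is unbroken if and only if its ternary index has no digit $1$, so there are $2^m$ unbroken rows. On each horizontal grid line bordering an unbroken row, put $\chi(x)=x_1$. On every other horizontal grid line, put $\chi(x)=1_{\{x_1>1/2\}}$. On a line of the second kind, the two squares adjacent to the central segment have both been removed, so the jump of $\chi$ is not along a side of any $Q_w$. Therefore
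\[
\sum_{|w|=m}X_w(\chi)\le4\cdot2^m3^{m(1-p)}.
\]

Let $f\in\cF$ and $j=k-m$. Define $g$ on $V_k$ by $g(F_wx)=b_w(\chi(x),x_2)$ for $|w|=j$ and $x\in V_m$, where $b_w$ is the bilinear function with the same corner values as $f\circ F_w$. This is consistent on common sides, because $\chi(x)=x_1$ on $\partial Q$. With $\theta:=2\rho3^{1-p}$, we have
\[
\rho^k\sum_{|w|=k}X_w(g)\le C\theta^m\cE(f),\qquad\rho^k\sum_{|w|=k}Y_w(g)\le C(8\rho)^m\cE(f).
\]
Let $\tilde f_k=J_kg$, where the interpolation uses the pair $(\sx,h_k)$. Then $\tilde f_k\to f$ uniformly. By \eqref{eq:interp}, the energies $\cE(\tilde f_k)$ are bounded in $k$. Evaluating \eqref{eq:interp} on $\{\phi_k\le t\}$ and using the tower recursion gives
\[
\cG_0(\tilde f_k)\le C\big(\theta^m+(8\rho)^m\eta\big)\cE(f).
\]
By Lemma \ref{lem:basic}(\ref{b:lsc}), the same bound holds for $\cG_0(f)$. Lemma \ref{lem:rho} says that $\theta<1$. Sending $\eta\to0$ and then $m\to\infty$ shows that $\cG_0(f)=0$ for every $f$, a contradiction.
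\end{proof}

\begin{lemma}\label{lem:proportion}
There is $A>0$ such that $\cG_k(f)\ge\frac1{A+1}\cE(f)$ for all $k\ge0$ and all $f\in\cF$.
\end{lemma}

\begin{proof}
The idea is to find, inside every cell, a connected set on which $f$ is almost constant, and then to link these sets across levels. Fix $\tau>0$, and let $k_0$ be such that Lemma \ref{lem:cross} holds for $k\ge k_0$. Constants in this proof may depend on $c_0$, but not on $\tau$ or $k$.

\emph{Step 1: crossings.} Let $k\ge k_0$ and $g_1,\dots,g_{32}\in\cF$. We claim that there is a continuum in $K$, meeting the left and right sides, on which each $g_i$ has oscillation at most $C(\sum_i\cH_k(g_i))^{1/p}$. We may assume that some $g_i$ is nonconstant, so that this bound is positive.

Let $h(x)$ be the infimum of $\max_i\osc_\gamma g_i$ over continua $\gamma\subset K$ which contain $x$ and meet the left side. Each cell is a continuum and can be adjoined to $\gamma$. Hence $\osc_{K_w}h\le\max_i\osc_{K_w}g_i$ for every $w$. By Lemma \ref{lem:basic}(\ref{b:dom}), $h\in\cF$ and $\mu_h\le C\sum_i\mu_{g_i}$.

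Let $\delta$ be the minimum of $h$ on the right side. If $\delta>0$, then $\min(h/\delta,1)$ is a horizontal potential, so $c_0\delta^p\le C\sum_i\cH_k(g_i)$. This proves the claim. The same argument gives a continuum meeting the top and bottom sides.

\emph{Step 2: gluing reflected copies.} Let $f\in\cF$ and $k\ge k_0$. Apply Step 1 at level $k+1$ to the $32$ functions $f\circ F_i\circ\sigma$, with $\sigma\in\cS$. Their $\cH_{k+1}$-energies sum to $4\rho^{-1}\cH_k(f)$. Let $\gamma$ and $\gamma'$ be the horizontal and vertical crossings obtained, and put $Y=\bigcup_{\sigma\in\cS}\sigma(\gamma\cup\gamma')$.

A horizontal and a vertical crossing of a square must intersect, so $Y$ is a continuum. It is $\cS$-invariant and meets all four sides. Hence $F_i(Y)$ meets $F_{i'}(Y)$ whenever $Q_i$ and $Q_{i'}$ share a side. So $Z=\bigcup_iF_i(Y)$ is a continuum with the following properties:
\begin{itemize}
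\item $Z$ meets all four sides of $Q$, and it contains a vertical crossing of each $Q_i$;
\item $\osc_Zf\le C\,\cH_k(f)^{1/p}$.
\end{itemize}

\emph{Step 3: linking the levels.} For each word $w$, apply Step 2 to $f\circ F_w$ at level $k+|w|$, and let $Z_w$ be the image under $F_w$ of the resulting set. The tower recursion gives
\[
\osc_{Z_w}f\le C\rho^{-|w|/p}\cH_k(f)^{1/p}.
\]
The set $Z_{wi}$ is a horizontal crossing of $Q_{wi}$, so it meets $Z_w$. Sum along the address of an arbitrary point, using $\rho>1$ and the continuity of $f$. We obtain
\[
(\osc_Kf)^p\le C\,\cH_k(f)\qquad(k\ge k_0).
\]

Now let $k\ge0$ be arbitrary. For $j\ge k_0$, apply the last bound to each $f\circ F_w$ with $|w|=j$, at level $k+j$. Summing gives $O_j(f)\le C\cH_k(f)$. By Lemma \ref{lem:basic}(\ref{b:energy}), $\cE(f)\le C(\cG_k(f)+\tau\cE(f))$. Let $\tau\to0$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:iterate}}

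Let $\phi_k$ and $\cG_k$ be as in Lemma \ref{lem:ratio}. Since $t>\kappa$, some $f$ satisfies $\int\phi_0\,d\mu_f<t\,\cE(f)$. For this $f$ we have $\cG_0(f)>0$. So Lemma \ref{lem:proportion} applies and gives a constant $A$, which is defined without reference to $C_0$.

Suppose $C_0\ge t$ and $\cE_k\le C_0\cE$ for all $k$. Then $\mu_f^k\le C_0\mu_f$ on cylinders, so $\phi_k\le C_0$ a.e. Splitting $\Sigma$ into the good set $\{\phi_k\le t\}$ and its complement gives
\[
\cE_k(f)\le t\,\cG_k(f)+C_0\big(\cE(f)-\cG_k(f)\big)\le\Big(C_0-\frac{C_0-t}{A+1}\Big)\cE(f)=C_1\cE(f).
\]
This completes the proof. \qed

\subsection{Iterating the Improvement}

\begin{prop}\label{prop:rigid}
For every tower $(\cE_k)$, there is $\kappa\ge0$ such that $\cE_0=\kappa\cE$.
\end{prop}

\begin{proof}
Let $\kappa$ be as in Proposition \ref{prop:iterate}, and fix $t>\kappa$. By Definition \ref{def:tower}, some $C_0\ge t$ satisfies the hypothesis of that proposition. After $N$ applications with the same $A$, we get
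\[
\cE_k\le\Big(t+\Big(\frac A{A+1}\Big)^N(C_0-t)\Big)\cE\qquad\text{for all }k.
\]
Letting $N\to\infty$ and then $t\downarrow\kappa$ gives $\cE_0\le\kappa\cE$. The opposite inequality is the definition of $\kappa$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}}\label{sec:proof}

Fix a material $W$. We will show that subsequential limits of $\rho^n\sE_n$ generate towers, so that Proposition \ref{prop:rigid} applies, and then that the resulting constant is the same for all subsequences. Both steps require changing boundary values at little cost in energy, as in \cite{CC}. We do this with a cutoff function and Lemma \ref{lem:collar}.

We begin with compactness. For $f\in\cF$, let $\Pi_nf$ be the function on $P_n$ which is bilinear on each square of level $n$ and agrees with $f$ on $V_n$. Then $\Pi_nf\to f$, and
\begin{equation}\label{eq:Pi}
\rho^n\int_QW\big(x,\nabla((\Pi_nf)\circ F_w)\big)\,dx\le C\mu_f([w])\qquad(|w|=n).
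\end{equation}

Conversely, let $g\in W^{1,p}(P_n)$. For $v\in V_n$, let $\bar g(v)$ be the average of $g$ over the level-$n$ squares containing $v$. These squares are connected through their sides, because distinct holes have disjoint closures. So the Poincar\'e inequality gives
\[
D_n(\bar g)\le C\sE_n(g),\qquad\max_{|w|=n}\|g\circ F_w-\bar g(F_w0)\|_{L^p(Q)}^p\le C\sE_n(g).
\]
In particular, $\hat g:=J_n\bar g$ satisfies $\cE(\hat g)\le C\rho^n\sE_n(g)$.

Suppose $\rho^n\sE_n(g_n)$ is bounded. Then $\sE_n(g_n)\to0$ and the functions $\hat g_n$ are equicontinuous. So $g_n\to f$ if and only if $\hat g_n\to f$ uniformly. In that case $\cE(f)\le C\liminf\rho^n\sE_n(g_n)$, and
\begin{equation}\label{eq:cellwise}
\max_{|w|=n}\|g_n\circ F_w-f(F_w0)\|_{L^p(Q)}\to0.
\end{equation}

Apply the compactness theorem for $\Gamma$-convergence \cite[Theorem 8.5]{DM} in the separable space $C(K)$ to the functionals $f\mapsto\inf\{\rho^n\sE_n(g):\hat g=f\}$. It shows that every subsequence of $\rho^n\sE_n$ has a $\Gamma$-convergent subsequence. Each limit $\cE'$ inherits convexity, homogeneity and reflection symmetry, so it satisfies Axioms \ref{ax:norm} and \ref{ax:sym}. By the bounds above,
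\begin{equation}\label{eq:twosided}
c\,\cE\le\cE'\le C\cE.
\end{equation}

The next lemma transfers an energy bound from one level $m$ to every level $m+k$, with an error which does not accumulate as $k$ grows.

\begin{lemma}\label{lem:glue}
Suppose $\rho^m\sE_m$ $\Gamma$-converges to $\cE'$ along an infinite set $\cN$. Fix $l\ge1$ and $\delta>0$. For all sufficiently large $m\in\cN$, the following holds for every $f\in\cF$ and every $k\ge0$. There is $g\in W^{1,p}(P_{m+k})$ such that $g=\Pi_{m+k}f$ on $\partial Q$, $d_{m+k}(g,f)\le\delta\,\cE(f)^{1/p}$, and
\begin{equation}\label{eq:glue}
\rho^{m+k}\sE_{m+k}(g)\le\rho^k\sum_{|w|=k}\cE'(f\circ F_w)+C\mu_f(S_{k,l})+\delta\,\cE(f).
\end{equation}
The constant $C$ depends only on $p$ and $W$.
\end{lemma}

\begin{proof}
It is enough to treat $k=0$. Indeed, applying that case to each $f\circ F_w$ gives functions which agree on common sides, and \eqref{eq:glue} follows by summing.

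Suppose the case $k=0$ fails for functions $f_m$, for infinitely many $m\in\cN$. These functions are nonconstant, so we may normalize them by $f_m(0)=0$ and $\cE(f_m)=1$. Along a subsequence, $f_m\to f$ uniformly. Let $g_m$ be a recovery sequence for $f$. By Lemma \ref{lem:basic}(\ref{b:lsc}),
\[
\rho^m\sE_m(g_m)=\cE'(f)+o(1)\le\cE'(f_m)+o(1).
\]

Let $\zeta=J_l1_{V_l\setminus\partial Q}$ and $\zeta_m=\Pi_m\zeta$. For $m\ge l$, the function $\zeta_m$ vanishes on $\partial Q$ and equals $1$ on the level-$l$ squares not meeting $\partial Q$. Put
\[
\tilde g_m=\zeta_mg_m+(1-\zeta_m)\Pi_mf_m.
\]
This function has the required boundary values, and $d_m(\tilde g_m,f_m)\to0$ by \eqref{eq:cellwise}. Its gradient is the sum of two fields.

The first is $\zeta_m\nabla g_m+(1-\zeta_m)\nabla\Pi_mf_m$. By convexity and \eqref{eq:Pi}, its rescaled energy is at most $\rho^m\sE_m(g_m)+C\mu_{f_m}(S_{0,l})$. The second is $(g_m-\Pi_mf_m)\nabla\zeta_m$. Its rescaled energy is at most
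\[
C\rho^mD_m(\zeta)\max_{|w|=m}\|(g_m-\Pi_mf_m)\circ F_w\|_{L^p(Q)}^p,
\]
which tends to $0$ by \eqref{eq:cellwise}. By Minkowski's inequality, $\tilde g_m$ satisfies \eqref{eq:glue} with $f=f_m$ and $k=0$ for large $m$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:subseq}
Every subsequential $\Gamma$-limit of $\rho^n\sE_n$ equals $\kappa\cE$ for some $\kappa\in(0,\infty)$.
\end{lemma}

\begin{proof}
By a diagonal argument, we may refine the subsequence $(n_j)$ so that $\rho^{n_j-k}\sE_{n_j-k}$ $\Gamma$-converges to a limit $\cE_k$ for each $k\ge0$. Restricting a recovery sequence to the eight squares of level one shows that
\[
\cE_k(f)\ge\rho\sum_i\cE_{k+1}(f\circ F_i).
\]
For the opposite inequality, apply Lemma \ref{lem:glue} with $\cE'=\cE_{k+1}$ and with $1$ in place of $k$. Let $l\to\infty$ and $\delta\to0$ sufficiently slowly as $j\to\infty$. By Lemma \ref{lem:collar}, this produces a sequence converging to $f$ whose rescaled energies have limit superior at most $\rho\sum_i\cE_{k+1}(f\circ F_i)$.

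So $(\cE_k)$ is a tower, and Proposition \ref{prop:rigid} gives $\cE_0=\kappa\cE$. By \eqref{eq:twosided}, $\kappa>0$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:gamma} and \ref{thm:main}]
Let $\kappa\cE$ be the limit along some subsequence $\cN$. Given $l$ and $\delta$, fix one $m\in\cN$ for which Lemma \ref{lem:glue} holds. For an arbitrary $n\ge m$, apply the lemma with $k=n-m$. Since $\cE$ is self-similar, the right side of \eqref{eq:glue} is at most
\[
(\kappa+\delta)\cE(f)+C\sup_k\mu_f(S_{k,l}).
\]
By Lemma \ref{lem:collar} and a diagonal argument, each $f\in\cF$ therefore has a sequence $g_n\to f$, defined for \emph{all} $n$, such that
\begin{equation}\label{eq:full}
g_n=\Pi_nf\ \text{ on }\partial Q,\qquad\limsup_{n\to\infty}\rho^n\sE_n(g_n)\le\kappa\cE(f).
\end{equation}
Hence every other subsequential limit $\kappa'\cE$ has $\kappa'\le\kappa$. Exchanging the two subsequences gives $\kappa'=\kappa$. This proves Theorem \ref{thm:gamma}.

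Let $c_*>0$ be the minimum of $\cE$ over horizontal potentials. Applying \eqref{eq:full} to a minimizer gives $\limsup\rho^n\cC_n^{\mathrm h}\le\kappa c_*$.

For the lower bound, let $g_n$ attain $\cC_n^{\mathrm h}$. By truncation we may assume $0\le g_n\le1$. Every subsequence has a further subsequence along which $g_n\to f$ for some $f\in\cF$. On a square meeting the left side, $g_n$ has zero trace on one side, so its average there is $O(\sE_n(g_n)^{1/p})=o(1)$. Thus $f=0$ on the left side, and likewise $f=1$ on the right side. Theorem \ref{thm:gamma} now gives $\liminf\rho^n\cC_n^{\mathrm h}\ge\kappa c_*$.

In the same way, $\rho^n\cC_n^{\mathrm v}$ converges to $\kappa$ times the minimum of $\cE$ over vertical potentials. This minimum is also $c_*$, because $\cE$ is invariant under reflection in a diagonal.
\end{proof}

\subsection{Uniqueness of the $p$-Energy}

\begin{proof}[Proof of Theorem \ref{thm:unique}]
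Let $\cE'$ be a $p$-energy. By Axiom \ref{ax:bound} and Lemma \ref{lem:basic}(\ref{b:energy}), $\cE'\le C\cE$. By the other three axioms, the constant sequence $\cE_k=\cE'$ is a tower. Proposition \ref{prop:rigid} gives the result.
\end{proof}

In particular, for $p>p_c$ the energies constructed in \cite{Shi,Kig,MS} agree up to constants. Up to a constant, $\cE$ does not depend on the Banach limit used to define it.

\subsection{Graph Approximations}

Theorems \ref{thm:main} and \ref{thm:gamma} also hold for the graph energies
\[
\sE_n(g)=\sum_{|w|=n}\big(r_1X_w(g)+r_2Y_w(g)\big),\qquad g\colon V_n\to\RR,
\]
where $r_1,r_2>0$. In Section \ref{sec:proof}, take $\bar g=g$ and $\Pi_nf=f|_{V_n}$, and replace averages and $L^p(Q)$ norms by means and maxima over the four corners. The only other property of $\sE_n$ used there is the decomposition of the gradient in Lemma \ref{lem:glue}. Along an edge $e$ from $v$ to $v'$, it becomes
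\[
\Delta_e\big(\zeta g+(1-\zeta)g'\big)=\zeta(v)\Delta_eg+(1-\zeta(v))\Delta_eg'+(g-g')(v')\,\Delta_e\zeta,
\]
and the estimates are unchanged. Taking $r_1=r_2=1$ shows that the discrete $p$-energies $\rho^nD_n$ $\Gamma$-converge along the full sequence.

\end{document}
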